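\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remarks}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\centerline{LIPSCHITZ ISOMORPHIC SUBSPACES OF $c_0$}
\centerline{NEED NOT BE LINEARLY ISOMORPHIC}
\vskip 1cm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\centerline{Abstract}

We construct a continuum of closed subspaces of $c_0$ which are mutually Lipschitz isomorphic, although none of them is linearly isomorphic to a complemented subspace of another. We also construct a subspace of $c_0$ which is Lipschitz isomorphic to a complex Banach space and admits no complex structure. The obstructions are topological. Through a multiplicative version of Enflo's trace, a linear isomorphism would produce a nowhere vanishing tangent vector field on an even dimensional sphere. A Lipschitz map escapes this by letting the singularity of the field move with the point.

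\section{Introduction}

The Lipschitz isomorphism problem asks whether the metric of a Banach space, known up to Lipschitz equivalence, determines its linear structure. Non separable counterexamples go back to Aharoni and Lindenstrauss [A-L]. In the separable case most positive results come from differentiation, and so concern spaces with the Radon-Nikod\'ym property. The outstanding exception is the work of Godefroy, Kalton and Lancien [G-K-L]. They proved that a space which is Lipschitz isomorphic to a subspace of $c_0$ embeds linearly into $c_0$, and deduced that $c_0$ is determined by its Lipschitz structure. We refer to [B-L] for an account of this theory. The natural statement which would contain both theorems is that every subspace of $c_0$ is determined by its Lipschitz structure. The main result of this paper is that this statement is false.

The general separable problem, recalled at the beginning of [G-K-L], was recently answered in the negative in the preprint [O1]. Further examples are given in [O2], and by Tanaka [T] at Lipschitz distance one. None of these pairs lies in $c_0$. Those of [O1] and [T] are built from Lipschitz-free spaces and involve copies of $c_0(\ell_2)$, while the space of [O2] contains no copy of $c_0$. Our construction is independent of these papers and rests on a different mechanism. It produces asymptotically uniformly flat spaces, whose duals are separable and mutually isomorphic.

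\medskip
Here is how the paper is organized. The main results (Theorems 2.1 and 2.2) are stated in Section 2, where we also build our linear tool (Proposition 2.4). This is a scale of subspaces $Z_w$ of $c_0$ on which every operator has a normalized trace. The trace is continuous for bounded pointwise convergence, as in the work of Enflo [E] and Davie [D]. It is moreover multiplicative. The use of random norms to force operators to be nearly scalar originates with Gluskin [Gl], Szarek [S] and Mankiewicz [M]. We need both properties for the same functional, and we give a complete proof.

In Section 3 we define our spaces and distinguish them linearly. An element of such a space consists of a vector $z$ and of functions $u_n$, defined on nets of even dimensional spheres, such that $u_n(\theta)$ is asymptotically equal to $v_n(\theta)\otimes z$. Here $v_n(\theta)$ is either a fixed vector $e$ or the position vector $\theta$. To pass from the first choice to the second, one would like to multiply $u_n(\theta)$ by an invertible matrix which depends continuously on $\theta$ and maps $e$ to $\theta$. The hairy ball theorem forbids this, and the trace shows that a linear isomorphism has no other way to proceed (Propositions 3.2 and 3.3).

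Section 4 contains the non linear argument. The required matrices do exist outside any small cap of the sphere. We place the cap at a point which encodes $z$, so that on the cap $z$ can be read off approximately from $\theta$, and the error can be corrected. The radius of the cap depends on the point, and the matrices vary slowly with its logarithm. Slow variation of this kind is familiar from Ribe's work [R]. Section 5 treats complex structures and gathers some remarks.

\medskip
{\sl Notation}: All spaces are real, and operators are bounded and linear. A Lipschitz isomorphism is a bijection which is Lipschitz together with its inverse. Euclidean norms are written $|\cdot|$ and Hilbert-Schmidt norms $\|\cdot\|_{HS}$. If $F$ is finite dimensional, $F\otimes Y$ carries the injective norm $\sup\{\|(\varphi\otimes I)u\|:\varphi\in F^*,\ \|\varphi\|\le1\}$. The letter $C$ stands for absolute constants, which may change from line to line.

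\section{MAIN RESULTS. A MULTIPLICATIVE TRACE}

We shall prove the following two theorems.

\begin{Thm}
There is a family $(X_A)_{A\subset\N}$ of closed subspaces of $c_0$ such that:

\noindent (i) any two of these spaces are Lipschitz isomorphic;

\noindent (ii) if the symmetric difference $A\triangle B$ is infinite, then $X_A$ is not linearly isomorphic to a complemented subspace of $X_B$.
\end{Thm}

\begin{Thm}
There are closed subspaces $X$ and $E$ of $c_0$ such that $X$ is Lipschitz isomorphic to $E\oplus E$, but no operator $J$ on $X$ satisfies $J^2=-I$.
\end{Thm}

The rest of this section provides the building blocks. For $i\ge1$, let $H_i=\ell_2^{2^i}$, $E_i=H_i\oplus_2H_{i+1}$ and $d_i=\dim E_i=3\cdot2^i$. We denote by $P_i$ the coordinate projections of $\prod_iH_i$ and by $Z_{00}$ the subspace of finitely supported sequences. Let $\Gamma_i$ be disjoint index sets with $2^{13i}$ elements, and $\Gamma_0=\emptyset$. To each $a\in\Gamma_i$ we attach a vector $\gamma_a\in E_i$ with coordinates $\pm1$, and the unit vector $\eta_a=\gamma_a/\sqrt{d_i}$. When $j$ is fixed, $\Av$ denotes the average over $a\in\Gamma_j$, and $\gamma\otimes z$ is the operator $u\mapsto\ip u\gamma z$ on $E_j$.

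\begin{Lem}
The vectors $\gamma_a$ can be chosen so that the following holds for all large $j$.

\noindent (i) $|\ip{P_j\eta_a}{P_j\eta_b}|\le2^{-j/3}$ for distinct $a,b\in\Gamma_{j-1}\cup\Gamma_j$.

\noindent (ii) $\|\Av\gamma_a\otimes\gamma_a-I\|\le2^{-j}$, and every operator $M$ on $E_j$ satisfies
$$\Av\ip{M\gamma_a}{\gamma_a}^2\le(\tr M)^2+3\|M\|_{HS}^2.$$

\noindent (iii) If $W:E_j\to H_1\oplus_2\dots\oplus_2H_{10j+1}$ has norm at most $j$, then all but at most $2^{12j}$ indices $a\in\Gamma_j$ satisfy
$$|\ip{W\gamma_a}{\eta_b}|\le j|W^*\eta_b|+2^{-j}\quad\text{for all }b\in\Gamma_1\cup\dots\cup\Gamma_{10j},\ b\ne a.$$
\end{Lem}

\begin{proof}
Choose all signs independently at random. By the Borel-Cantelli lemma it suffices to show that the probabilities of failure are summable in $j$. For (i) this follows from Hoeffding's inequality. The same inequality shows that, outside events of summable probabilities, the average over $\Gamma_j$ of each monomial of degree at most 4 in the coordinates is within $2^{-5j}$ of its expectation. For a random sign vector $\gamma$ we have $\mathbb E\ip{M\gamma}\gamma^2\le(\tr M)^2+2\|M\|_{HS}^2$. Since the absolute values of the entries of $M$ sum to at most $d_j\|M\|_{HS}$, (ii) follows.

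For (iii), first fix $W$. Call $a$ exceptional if $|\ip{W\gamma_a}{\eta_b}|>j|W^*\eta_b|$ for some $b=b(a)\ne a$ in the given range. Every subgraph of the graph with edges $\{a,b(a)\}$ has at most as many edges as vertices, so this graph is 3-colourable. Hence, if more than $2^{12j}$ indices are exceptional, there is a set $D$ of $k=\lceil2^{12j}/3\rceil$ exceptional indices with $b(D)\cap D=\emptyset$.

Fix $D$ and the map $b$ on $D$, and condition on the vectors indexed outside $D$. The $k$ inequalities become independent events, each of probability at most $2e^{-j^2/2}$. Summing over $D$ and $b$, we get a probability at most
$$\big(2^{13j}\cdot2^{130j+1}\cdot2e^{-j^2/2}\big)^k\le e^{-k}$$
for large $j$. The operators $W$ form a ball in a space of dimension at most $12\cdot2^{11j}$, and this ball has a $4^{-j}$-net with at most $\exp(Cj2^{11j})$ points. We take a union bound over the net. Passing to an arbitrary $W$ costs $4^{-j}(\sqrt{d_j}+j)\le2^{-j}$.
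\end{proof}

We fix such vectors and note some consequences, valid for large indices. Let $V$ map $E_j$ into a Hilbert space. By (ii), $\Av|V\gamma_a|^4\le4\|V\|_{HS}^4$. Thus $|V\gamma_a|>j\|V\|_{HS}$ for a proportion at most $4j^{-4}$ of the indices $a$, and
\begin{equation}\label{small}
\Av 1_D(a)|V\gamma_a|^2\le2\sqrt\delta\,\|V\|_{HS}^2\quad\text{if $D\subset\Gamma_j$ has proportion $\delta$.}
\end{equation}
By (i), the Gram matrix of at most $2^{l/3}$ of the vectors $P_l\eta_b$ has norm at most 2. Therefore, if $V$ takes its values in $H_l$ and $\|V\|_{HS}\le1$, then
\begin{equation}\label{count}
\#\{b\in\Gamma_{l-1}\cup\Gamma_l:\ |V^*P_l\eta_b|>2^{-l/10}\}\le2\cdot2^{l/5}.
\end{equation}
Similarly, if $D\subset\Gamma_i$ and $\#D\le5\cdot2^{i/5}$, then
\begin{equation}\label{gram}
\Big|\sum_{b\in D}s_b\eta_b\Big|^2\le2\sum_{b\in D}s_b^2,\qquad\sum_{b\in D}\ip u{\eta_b}^2\le2|u|^2\quad(u\in E_i).
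\end{equation}

A {\sl weight} is a sequence $w$ with $1\le w_i\le i^2$ and $1/4\le w_{i+1}/w_i\le4$. For $z\in\prod_iH_i$ we put
$$\|z\|_w=\sup_i\,w_i\max\Big(|P_iz|,\ i^5\max_{b\in\Gamma_i}|\ip z{\eta_b}|\Big).$$
Let $\widehat Z_w$ be the Banach space on which this norm is finite, and $Z_w$ the closure of $Z_{00}$ in it. Then $Z_w$ is isometric to a subspace of a $c_0$-sum of finite dimensional spaces. For an operator $T:Z_w\to\widehat Z_{w'}$ we set
$$t_j(T)=2^{-j}\tr(P_jT|_{H_j}).$$

\begin{Prop}
Let $w,w',w''$ be weights. For every $T:Z_w\to\widehat Z_{w'}$ the limit $\chi(T)=\lim_jt_j(T)$ exists, and $|\chi(T)|\le C\|T\|$. Moreover:

\noindent (i) If $\sup_iw'_i/w_i=\infty$, then $\chi(T)=0$.

\noindent (ii) If $(T_\alpha)$ is a bounded net and $P_iT_\alpha z\to P_iTz$ for all $i$ and $z$, then $\chi(T_\alpha)\to\chi(T)$.

\noindent (iii) $\chi(TS)=\chi(T)\chi(S)$ for every $S:Z_{w''}\to Z_w$.
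\end{Prop}

Note that $\chi(T)$ depends only on the matrix of $T$, and that $\chi$ takes the value 1 on formal inclusions. For $W:E_j\to\widehat Z_w$, we write $\tr W$ for the trace of $(P_j+P_{j+1})W$, and we let
$$[W]_w=\sup_i\,w_i\max\Big(\|P_iW\|_{HS},\ i^5\max_{b\in\Gamma_i}|W^*\eta_b|\Big).$$
The proposition rests on the next lemma. Its proof is a truncation, modelled on the dual proof of Khintchine's inequality in $L_1$ (see e.g. [H-M]). The symbol $o(1)$ refers to $j\to\infty$ and is uniform in all other data.

\begin{Lem}
Let $j$ be large, and let $W:E_j\to Z_{00}$ satisfy $[W]_w\le1$ and $\tr W=0$. There are $z_a\in Z_{00}$, $a\in\Gamma_j$, such that
$$\|z_a\|_w\le Cj\qquad\text{and}\qquad[W-\Av\gamma_a\otimes z_a]_w=o(1).$$
\end{Lem}

\begin{proof}
Call $a\in\Gamma_j$ good if
\begin{gather*}
w_i|P_iW\gamma_a|\le j\quad(i\le10j+1),\\
w_ii^5|\ip{W\gamma_a}{\eta_b}|\le2j\quad(i\le10j,\ b\in\Gamma_i).
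\end{gather*}
The first condition fails for a proportion at most $4(10j+1)j^{-4}$ of the indices. The second one, for $b\ne a$, fails for a proportion at most $2^{-j}$ by Lemma 2.3 (iii). For $b=a$ we use $\tr W=0$: Lemma 2.3 (ii) gives $\Av\ip{W\gamma_a}{\eta_a}^2\le6/d_j$. So all but a proportion $o(1)$ of the indices are good.

For $i\le10j$ let $D_i=\emptyset$. For $i>10j$, let $D_i$ be the set of $b\in\Gamma_i$ such that $w_l|W^*P_l\eta_b|>2^{-l/10}$ for $l=i$ or $l=i+1$. By (\ref{count}), $\#D_i\le5\cdot2^{i/5}$. The set $D=\bigcup D_i$ is finite. For $y\in Z_{00}$ and $s\in\R^D$ put
$$\Lambda(y,s)=y+\sum_{b\in D}\big(s_b-\ip y{\eta_b}\big)\eta_b.$$
By (\ref{gram}),
\begin{equation}\label{block}
|P_i\Lambda(y,s)|^2\le C\sum_{|l-i|\le1}|P_ly|^2+C\sum_{b\in D_{i-1}\cup D_i}s_b^2.
\end{equation}
Suppose that, for some $a\in\Gamma_j$, we have $P_iy\in\{0,P_iW\gamma_a\}$ for all $i$ and $s_b\in\{0,\ip{W\gamma_a}{\eta_b}\}$ for all $b\in D$. We claim that for $b\in\Gamma_i$
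\begin{equation}\label{slab}
\ip{\Lambda(y,s)}{\eta_b}=\frac{o(1)}{w_ii^5}+
\begin{cases}\ip y{\eta_b}&\text{if }i\le10j,\\ s_b&\text{if }b\in D,\\ 0&\text{otherwise.}\end{cases}
\end{equation}
Indeed, the indices $b'\ne b$ of $D$ contribute only if $i\ge10j$, and then $\sqrt{d_j}\le2\cdot2^{i/20}$. At most $C2^{i/5}$ of them contribute, with coefficients at most $C\sqrt{d_j}/w_i$ and with $|\ip{\eta_{b'}}{\eta_b}|\le2\cdot2^{-i/3}$. Their total contribution is thus at most $C2^{-i/12}/w_i$. Moreover, if $i>10j$ and $b\notin D$, then $|\ip y{\eta_b}|\le C\sqrt{d_j}\,2^{-i/10}/w_i\le C2^{-i/20}/w_i$. This proves (\ref{slab}).

If $a$ is not good, let $y^a=0$ and $s^a=0$. If $a$ is good, obtain $y^a$ from $W\gamma_a$ by deleting each block for which $w_i|P_iW\gamma_a|>j$. For $b\in D_i$, let $s^a_b=\ip{W\gamma_a}{\eta_b}$ if the blocks $i$ and $i+1$ are both kept and $w_ii^5|\ip{W\gamma_a}{\eta_b}|\le j$, and let $s^a_b=0$ otherwise. Set $z_a=\Lambda(y^a,s^a)$. Each nonzero $s_b^a$ equals $\ip{y^a}{\eta_b}$, so (\ref{gram}), (\ref{block}) and (\ref{slab}) give $\|z_a\|_w\le Cj$.

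The error $e_a=W\gamma_a-z_a$ equals $\Lambda(\bar y^a,\bar s^a)$, where $\bar y^a=W\gamma_a-y^a$ and $\bar s^a_b=\ip{W\gamma_a}{\eta_b}-s^a_b$. Each of the quantities $P_i\bar y^a$ and $\bar s_b^a$ is nonzero only for a proportion $o(1)$ of the indices $a$. The same holds for $\ip{\bar y^a}{\eta_b}$ when $b\in\Gamma_i$, $i\le10j$. By (\ref{gram}), $\sum_{b\in D_i}|W^*\eta_b|^2\le C/w_i^2$. Hence (\ref{small}), (\ref{block}) and (\ref{slab}) yield
$$\Av|P_ie_a|^2=\frac{o(1)}{w_i^2},\qquad\Av\ip{e_a}{\eta_b}^2=\frac{o(1)}{(w_ii^5)^2}\quad(b\in\Gamma_i).$$
By Lemma 2.3 (ii), $\|\Av\gamma_a\otimes x_a\|_{HS}^2\le2\Av|x_a|^2$ for vectors $x_a$ in any Hilbert space. So $[\Av\gamma_a\otimes e_a]_w=o(1)$. Finally $[W-\Av\gamma_a\otimes W\gamma_a]_w\le2^{-j}$, again by Lemma 2.3 (ii).
\end{proof}

\begin{proof}[Proof of Proposition 2.4]
Let $I_j$ be the inclusion of $E_j$ in $Z_{00}$ and let $\gamma$ be a random sign vector in $E_j$. By Hoeffding's inequality $\mathbb E\max_b\ip\gamma{\eta_b}^2\le Cj$, since only $b\in\Gamma_{j-1}\cup\Gamma_j\cup\Gamma_{j+1}$ matter. Hence $\mathbb E\|\gamma\|_w^2\le Cw_j^2d_j$, and
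\begin{equation}\label{TI}
[TI_j]_{w'}\le(\mathbb E\|T\gamma\|_{w'}^2)^{1/2}\le Cw_j\sqrt{d_j}\,\|T\|.
\end{equation}
Put $\tau_j(T)=\tr(TI_j)/d_j=\frac13t_j(T)+\frac23t_{j+1}(T)$. We always have $|\tr W|\le C\sqrt{d_j}\,[W]_w/w_j$. So (\ref{TI}) gives
\begin{equation}\label{ratio}
|\tau_j(T)|\le C\|T\|\,w_j/w'_j.
\end{equation}

Let $\phi(W)=\tr(TW)-\tau_j(T)\tr W$, and let $\Delta$ be the supremum of $|\phi(W)|$ over all $W:E_j\to Z_{00}$ with $[W]_w\le1$. It is finite, since $\|W\|\le[W]_w$. By (\ref{ratio}), for $a\in\Gamma_j$,
$$|\phi(\gamma_a\otimes z)|=\sqrt{d_j}\,\big|\ip{Tz}{\eta_a}-\tau_j(T)\ip z{\eta_a}\big|\le Cj^{-5}\sqrt{d_j}\,\|T\|\,\|z\|_w.$$
If $[W]_w\le1$, then $W_0=W-d_j^{-1}(\tr W)I_j$ has trace zero, $\phi(W_0)=\phi(W)$ and $[W_0]_w\le C$. Lemma 2.5 therefore gives $\Delta\le Cj^{-4}\sqrt{d_j}\,\|T\|+o(1)\Delta$. By density we conclude that, for $j$ larger than an absolute constant and for all $W:E_j\to Z_w$,
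\begin{equation}\label{key}
|\tr(TW)-\tau_j(T)\tr W|\le Cj^{-4}\sqrt{d_j}\,\|T\|\,[W]_w.
\end{equation}

Take first $W=P_jI_j$, for which $[W]_w\le Cj^2\sqrt{d_j}$. We obtain
$$\tfrac23|t_j(T)-t_{j+1}(T)|=|t_j(T)-\tau_j(T)|\le Cj^{-2}\|T\|.$$
So $t_j(T)$ and $\tau_j(T)$ converge to the same limit, uniformly on bounded sets of operators. This gives (ii), while (i) and the bound on $\chi$ follow from (\ref{ratio}). Take next $W=SI_j$. By (\ref{TI}) and (\ref{key}), $|\tau_j(TS)-\tau_j(T)\tau_j(S)|\le Cj^{-2}\|T\|\,\|S\|$, which proves (iii).
\end{proof}

We denote by $Z$, $Z_0$ and $Z_\infty$ the spaces given by the weights $1$, $i$ and $i^2$ respectively. Every $Z_w$ lies between $Z_\infty$ and $Z$, with contractive inclusions. From now on $q=200$.

\begin{Lem}
There is an operator $R:Z_0\to\ell_q$ such that $\|z\|_Z\le\|Rz\|$ for all $z\in Z_0$.
\end{Lem}

\begin{proof}
Let $\|z\|_{Z_0}\le1$ and let $i$ be large. By (\ref{count}), at most $5\cdot2^{i/5}$ indices $b\in\Gamma_i$ satisfy $|\ip z{\eta_b}|>2\cdot2^{-i/10}$. On these we use (\ref{gram}) and $i^5|\ip z{\eta_b}|\le1/i$. We get
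$$\sum_{b\in\Gamma_i}\big|i^5\ip z{\eta_b}\big|^q\le4i^{12-q}+2^{13i}\big(2i^52^{-i/10}\big)^q,$$
which is summable in $i$. Also $|P_iz|\le1/i$. By Dvoretzky's theorem there are $R_i:H_i\to\ell_q$ with $|h|\le\|R_ih\|\le2|h|$. Let $Rz$ have as its coordinates all the numbers $i^5\ip z{\eta_b}$ and all the coordinates of the vectors $R_iP_iz$.
\end{proof}

\section{THE SPACES AND THEIR LINEAR STRUCTURE}

Let $V_n=\ell_q^{2n}\subset\ell_q$, $F_n=V_n\oplus_\infty\R$ and $e=(0,1)\in F_n$. The unit sphere $\Sigma_n$ of $F_n$ is homeomorphic to $S^{2n}$. Let $\delta_n,\eps_n\in(0,1/4n]$. These numbers are arbitrary in this section and will be chosen in the next one.

Fix a finite $\delta_n$-net $\Theta_n$ of $\Sigma_n$, and call two points {\sl neighbours} if their distance is at most $4\delta_n$. For a function $f$ from $\Theta_n$ to a normed space, let
$$\|f\|_{(n)}=\max\Big(\max_\theta\|f(\theta)\|,\ n\max_{\theta,\theta'\text{ neighbours}}\|f(\theta)-f(\theta')\|\Big).$$

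Let $\mathcal M=\{(n,\theta):n\ge1,\ \theta\in\Theta_n\}$. Choose disjoint infinite sets $L_m\subset\{4^l:l\ge1\}$ for $m\in\mathcal M$, and let $Z_m$ be the space given by the weight
$$w^m_i=\max\Big(1,\ \max_{k\in L_m}k^24^{-|i-k|}\Big).$$
We also write $w^0_i=i$. If $k\in L_m$, then $w^m_k=k^2$, while $w_k^{m'}=1$ for the other $m'\in\mathcal M$. So Proposition 2.4 (i) gives
\begin{equation}\label{orth}
\chi(S)=0\quad\text{for all }S:Z_{m'}\to\widehat Z_m,\quad m\ne m'\text{ in }\mathcal M\cup\{0\}.
\end{equation}
If $F$ and $G$ are finite dimensional and $S:F\otimes Z_w\to G\otimes\widehat Z_{w'}$, we define $\chi(S):F\to G$ entrywise. Proposition 2.4 remains valid in this setting.

\begin{Def}
A {\sl field} is a sequence $v$ of functions $v_n:\Theta_n\to G_n$, where $G_n$ is a finite dimensional normed space and $\|v_n\|_{(n)}\le1$. Let $Y_n$ be the space of pairs $(x,u)$ of functions on $\Theta_n$ with $x(\theta)\in G_n\otimes Z$ and $u(\theta)\in G_n\otimes Z_{(n,\theta)}$, under the norm
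$$\|(x,u)\|=\max\Big(\|x\|_{(n)},\ \eps_n\max_\theta\|u(\theta)\|_{G_n\otimes Z_{(n,\theta)}}\Big).$$
We let $X(v)$ be the closed subspace of $Z_0\oplus_\infty(\sum_nY_n)_{c_0}$ consisting of all $(z,(x_n,u_n)_n)$ such that
$$u_n(\theta)-x_n(\theta)=v_n(\theta)\otimes z\qquad(n\ge1,\ \theta\in\Theta_n).$$
For $A\subset\N$, the space $X_A$ corresponds to $G_n=F_n$, with $v_n(\theta)=\theta$ if $n\in A$ and $v_n(\theta)=e$ if $n\notin A$.
\end{Def}

Replacing the dual balls of the $G_n$ by finite nets, we see that $X(v)$ embeds into a $c_0$-sum of spaces $Z_w$, and hence into $c_0$. Since $x_n$ is determined by $z$ and $u_n$, we also write the elements of $X(v)$ as $(z,(u_n))$.

For $m=(n,\theta)$, let $\pi_m:X(v)\to G_n\otimes Z_m$ be the map $(z,(u_k))\mapsto u_n(\theta)$. Let $\iota_m$ be the right inverse of $\pi_m$ which sets $z$ and all other values of the $u_k$ equal to zero. Define also
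$$\pi_0(z,(u_n))=z,\qquad\iota z=(z,(v_n\otimes z))\quad(z\in Z_\infty).$$
Then $\iota:Z_\infty\to X(v)$ has norm at most 1, and $\pi_0\iota$ is the inclusion of $Z_\infty$ in $Z_0$.

\begin{Prop}
Let $v,v'$ be fields. For $T:X(v)\to X(v')$ put
$$T_0=\chi(\pi_0T\iota)\in\R,\qquad T_n(\theta)=\chi\big(\pi_{(n,\theta)}T\iota_{(n,\theta)}\big):G_n\to G'_n.$$

\noindent (i) The maps $T\mapsto T_0$ and $T\mapsto T_n(\theta)$ are linear, and preserve compositions and identities.

\noindent (ii) $\|T_n\|_{(n)}\le C\|T\|$ for all $n\ge1$.

\noindent (iii) $\max_{\theta\in\Theta_n}\|T_n(\theta)v_n(\theta)-T_0v'_n(\theta)\|\to0$ as $n\to\infty$.
\end{Prop}

\begin{proof}
Write $T_m=T_n(\theta)$ when $m=(n,\theta)$. We first show that for every weight $w$ and every $Q:Z_w\to X(v)$,
\begin{equation}\label{diag}
\chi(\pi_mTQ)=T_m\,\chi(\pi_mQ)\qquad(m\in\mathcal M\cup\{0\}).
\end{equation}
Let $\Pi_k$ be the sum of the $\iota_{m'}\pi_{m'}$ over all $m'=(n,\theta)$ with $n\le k$. The definition of the norm gives $\|\Pi_k\|\le2$ and
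\begin{equation}\label{tail}
\lim_k\|(I-\Pi_k)\xi\|=\|\pi_0\xi\|\qquad(\xi\in X(v)).
\end{equation}
Put $S=\pi_mT$. Along a free ultrafilter, $S(I-\Pi_k)\xi$ converges coordinatewise. By (\ref{tail}), and since $\pi_0$ has dense range, the limit has the form $S_0\pi_0\xi$. Here $S_0$ is an operator from $Z_0$ to $\widehat Z_m$, tensored with $G'_n$ if $m=(n,\theta)$. By Proposition 2.4 (ii) and (iii),
$$\chi(SQ)=\lim_k\sum_{m'=(n',\theta'),\ n'\le k}\chi(S\iota_{m'})\chi(\pi_{m'}Q)+\chi(S_0)\chi(\pi_0Q).$$
By (\ref{orth}), only the term $m'=m$ survives if $m\ne0$. If $m=0$ only the last term survives, and the choice $Q=\iota$ shows that $\chi(S_0)=T_0$. This proves (\ref{diag}), and (i) follows.

For $f\in G_n$, define $Q:Z_\infty\to X(v)$ by letting $Qz$ have $u_n$ constantly equal to $f\otimes z$, while $\pi_0Qz$ and the other $u_k$ vanish. Then $\|Q\|\le\|f\|$, and (\ref{diag}) gives $T_n(\theta)f=\chi(\pi_{(n,\theta)}TQ)$ for all $\theta$. Considered with values in $G_n'\otimes Z$, the operator $\pi_{(n,\theta)}$ has norm at most 2, and $\pi_{(n,\theta)}-\pi_{(n,\theta')}$ has norm at most $2/n$ if $\theta,\theta'$ are neighbours. This gives (ii).

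Finally, choose any $\theta_n\in\Theta_n$ and any norm one functionals $\varphi_n$ on $G_n'$. The operators
$$(\varphi_n\otimes I)\big(\pi_{(n,\theta_n)}T\iota-v'_n(\theta_n)\otimes\pi_0T\iota\big):Z_\infty\to Z$$
have norm at most $\|T\|$ and tend to zero pointwise, by the definition of $X(v')$. Their traces therefore tend to zero. By (\ref{diag}) these traces are $\varphi_n(T_n(\theta_n)v_n(\theta_n)-T_0v_n'(\theta_n))$, and (iii) follows.
\end{proof}

Using a partition of unity subordinate to the open balls of radius $2\delta_n$ centred in $\Theta_n$, we interpolate $T_n$ by a continuous function $\widetilde T_n$ on $\Sigma_n$. By (ii),
\begin{equation}\label{interp}
\|\widetilde T_n(\theta)-T_n(\theta')\|\le C\|T\|/n\quad\text{if }\theta'\in\Theta_n,\ \|\theta-\theta'\|\le\delta_n.
\end{equation}

\begin{Prop}
If $X_A$ is linearly isomorphic to a complemented subspace of $X_B$, then $A\triangle B$ is finite.
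\end{Prop}

\begin{proof}
Let $T:X_A\to X_B$ and $T':X_B\to X_A$ satisfy $T'T=I$. Then $T'_0T_0=1$, and $T_n(\theta)$, $T'_n(\theta)$ are uniformly bounded and mutually inverse operators on $F_n$. These conclusions are symmetric in $A$ and $B$, so it is enough to deduce from them that $B\setminus A$ is finite.

Suppose it is infinite. By (\ref{interp}) and Proposition 3.2 (iii) there is $c>0$ such that, for large $n\in B\setminus A$ and all $\theta\in\Sigma_n$,
$$\|\widetilde T_n(\theta)g\|\ge c\|g\|\quad(g\in F_n),\qquad\|\widetilde T_n(\theta)e-T_0\theta\|\le\beta_n,$$
where $\beta_n\to0$. Fix a unit vector $f\in V_n$. If $\widetilde T_n(\theta)f=\lambda\theta$, then $|\lambda|\le C\|T\|$ and
$$c\le\big\|\widetilde T_n(\theta)\big(f-(\lambda/T_0)e\big)\big\|\le C\|T\|\beta_n/|T_0|,$$
which is impossible for large $n$. So $\widetilde T_n(\theta)f$ is never a multiple of $\theta$. Take its component orthogonal to $\theta$ for some Euclidean structure on $F_n$. This is a continuous nowhere vanishing tangent vector field on $S^{2n}$, contrary to the hairy ball theorem.
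\end{proof}

\section{THE LIPSCHITZ ISOMORPHISMS}

We write the points of $\Sigma_n$ as $\theta=(\omega,t)$, with $\max(\|\omega\|,|t|)=1$. Our first lemma confines the topological obstruction to a cap of the top face, with centre $s$ and radius $r$. The estimates do not depend on the dimension.

\begin{Lem}
For $0<\eps<1$ there is $C_\eps\ge1$ with the following property. For each $n$ there is a continuous map
$$\Omega:\Sigma_n\times\{s\in V_n:\|s\|\le1/4\}\times(0,1/4]\to GL(F_n),$$
whose partial derivatives in $s$ and $r$ are jointly continuous, such that:

\noindent (i) $\|\Omega\|\le C$ and $\|\Omega^{-1}\|\le C$;

\noindent (ii) $\|\partial_r\Omega\|\le C\eps/r$ and $\|\partial_s\Omega\|\le C_\eps/r$;

\noindent (iii) $\Omega(\theta,s,r)e=\theta$, unless $t=1$ and $\|\omega-s\|<r$.
\end{Lem}

\begin{proof}
Put $y=\omega-ts$. For $y\ne0$, let $\hat y=y/\|y\|$ and let $y^*=(\hat y_k^{\,q-1})_k$ be its norming functional. Both are smooth in $y$, and by H\"older's inequality their derivatives have norm at most $C/\|y\|$.

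Take a smooth $\psi:\R\to[0,1]$ with $|\psi'|\le2$, equal to 0 on $(-\infty,0]$ and to 1 on $[1,\infty)$. Let $h=\psi(\eps\log(r/\|y\|))$ if $t=1$, and $h=0$ if $t<1$. Since $\|y\|\ge3/4$ when $\|\omega\|=1$, the function $h$ vanishes near the edge of the top face. Define real numbers $\tau,\sigma$ and an operator $M$ on $F_n$ by
\begin{gather*}
\tau+i\sigma=(t+i\|y\|)\exp(i\pi h),\\
M(v,\lambda)=\big(v-(1+\tau)y^*(v)\hat y+\lambda\sigma\hat y,\ \sigma^3y^*(v)+\tau\lambda\big).
\end{gather*}
Then $M$ is the identity on $\ker y^*\subset V_n$. On the plane with basis $\hat y,e$ it has the matrix $\left(\begin{smallmatrix}-\tau&\sigma\\ \sigma^3&\tau\end{smallmatrix}\right)$, of determinant $-(\tau^2+\sigma^4)$. Since $3/4\le|\tau+i\sigma|\le2$, both $M$ and $M^{-1}$ have norm at most $C$.

The vector $y$ can vanish only if $|t|=1$. If $t=-1$, or if $t=1$ and $\|y\|\le r\exp(-1/\eps)$, then $\tau=-1$ and $\sigma=-t\|y\|$, so that
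$$M(v,\lambda)=\big(v-t\lambda y,\ -t\|y\|^3y^*(v)-\lambda\big).$$
This extends to a $C^1$ function of $y$ across $y=0$, with derivative bounded by $C$. Everywhere else $\|y\|\ge r\exp(-1/\eps)$, and the derivative of $M$ in $y$ is at most $C/\|y\|$. The dependence on $r$ is only through $h$, and $|\partial_rh|\le2\eps/r$.

Let $\Omega$ be $M$ followed by the shear $(v,\lambda)\mapsto(v+\lambda s,\lambda)$. Then (i) and (ii) hold. Outside the cap $h=0$, so $Me=(y,t)$ and $\Omega e=\theta$.
\end{proof}

We can now choose the parameters. Let $\eps$ be a small absolute constant, to be specified in the proof of Lemma 4.3, and put
$$L=4C_\eps/\eps,\qquad r_n=1/(Ln+4).$$
The letter $K$ will denote constants which may depend on $\eps$ and on the operator $R$ of Lemma 2.6, but not on $n$. The constants $C$ do not depend on $\eps$.

A partition of unity provides a continuous map $\zeta_n$ from $\Sigma_n$ into a finite dimensional subspace of $Z_{00}$ such that
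\begin{equation}\label{zeta}
\|R\zeta_n(\omega,t)-\omega\|\le{\rm dist}(\omega,R(Z_0))+r_n.
\end{equation}
In particular $\|\zeta_n(\theta)\|_Z\le3$. Choose $\eps_n\le1/4n$ such that $\eps_n\|\zeta_n(\theta)\|_{Z_\infty}\le r_n$ for all $\theta$. By compactness, we may choose $\delta_n\le r_n/4$ so small that each of
$$\Omega,\quad\Omega^{-1},\quad\eps^{-1}\partial_r\Omega,\quad\partial_s\Omega,\quad r_n^{-1}\zeta_n\ \text{(with values in $Z$)}$$
varies by at most $1/n$ between neighbours, whenever $\|s\|\le1/4$ and $r_n\le r\le1/4$. The estimates (i) and (ii) of Lemma 4.1 then hold for the norm $\|\cdot\|_{(n)}$ as well. The spaces $X_A$ are now completely defined, and in this section $G_n=F_n$.

Let $p_n$ be the natural projection of $\ell_q$ onto $V_n$. For $z\in Z_0$ set
$$\rho_n(z)=\frac{1+\|Rz\|}n+\|Rz-p_nRz\|.$$
These functions are positive, convex and $K$-Lipschitz, and they tend to zero pointwise. On the convex set $\mathcal D_n=\{(z,\rho):\rho\ge\rho_n(z)\}$ we define
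$$N=L\|Rz\|+4\rho,\qquad s=p_nRz/N,\qquad r=\rho/N.$$
Then $\|s\|\le1/L\le1/4$ and $r_n\le r\le1/4$. Let $\Omega_{z,\rho}$ be the function $\theta\mapsto\Omega(\theta,s,r)$ on $\Theta_n$. Any function $g$ from $\Theta_n$ to the operators on $F_n$ acts on both components of $Y_n$ by pointwise multiplication, with norm at most $2\|g\|_{(n)}$. We regard $\Omega_{z,\rho}$ as an operator on $Y_n$ in this way.

We have $\|\partial_\rho s\|\le4/(LN)$ and $|\partial_\rho r|\le1/N$, and the local Lipschitz constants of $s$ and $r$ in $(z,\rho)$ are at most $K/N$. Since $rN=\rho$, Lemma 4.1 and the choice of $L$ give
\begin{equation}\label{Om}
\|\Omega_{z,\rho}^{\pm1}\|_{(n)}\le C,\qquad\|\partial_\rho\Omega_{z,\rho}\|_{(n)}\le\frac{C\eps}\rho,\qquad{\rm Lip}_{\rm loc}(\Omega_{z,\rho})\le\frac K\rho,
\end{equation}
where the last expression is the local Lipschitz constant in $(z,\rho)$ for the norm $\|\cdot\|_{(n)}$. Put $f(\theta)=\Omega_{z,\rho}(\theta)e-\theta$, and define the correction term
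$$c_{z,\rho}=\big(f\otimes(z-N\zeta_n),\ -f\otimes N\zeta_n\big)\in Y_n.$$
The next lemma is where the position of the cap is used.

\begin{Lem}
We have $\|c_{z,\rho}\|\le C\rho$, and the map $(z,\rho)\mapsto c_{z,\rho}$ is $K$-Lipschitz on $\mathcal D_n$.
\end{Lem}

\begin{proof}
If $\|\omega-s\|\le3r$, then $\|N\omega-Rz\|\le3\rho+\|p_nRz-Rz\|\le4\rho$. By (\ref{zeta}), $\|NR\zeta_n(\theta)-N\omega\|\le4\rho+Nr_n\le5\rho$. Lemma 2.6 then gives
$$\|z-N\zeta_n(\theta)\|_Z\le9\rho.$$
Moreover $N\zeta_n$ varies by at most $\rho/n$ in $Z$ between neighbours, and $\eps_n\|N\zeta_n(\theta)\|_{Z_\infty}\le\rho$ everywhere. Suppose that $g:\Theta_n\to F_n$ is supported in $\{\|\omega-s\|\le2r\}$. All neighbours of its support satisfy $\|\omega-s\|\le3r$, and hence
\begin{equation}\label{loc}
\big\|\big(g\otimes(z-N\zeta_n),\ -g\otimes N\zeta_n\big)\big\|\le10\rho\,\|g\|_{(n)}.
\end{equation}
By Lemma 4.1 (iii) we may take $g=f$, and this gives the first assertion.

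Let now $(z',\rho')$ be at a small distance $d$ from $(z,\rho)$, with corresponding $f'$ and $N'$. Then (\ref{loc}) applies to $g=f-f'$, and $\|g\|_{(n)}\le Kd/\rho$ by (\ref{Om}). The remaining part of $c_{z,\rho}-c_{z',\rho'}$ is
$$\big(f'\otimes(z-z'-(N-N')\zeta_n),\ -f'\otimes(N-N')\zeta_n\big),$$
whose norm is at most $Kd$. So the pointwise Lipschitz constant is at most $K$ everywhere on the convex set $\mathcal D_n$.
\end{proof}

\begin{Lem}
There is $\kappa\in(0,1)$, independent of $n$, with the following property. For $z\in Z_0$ and $\xi\in Y_n$ let
$$U_n(z,\xi)=\Omega_{z,\rho}\,\xi+c_{z,\rho},\qquad\text{where }\rho=\rho_n(z)+\kappa\|\xi\|.$$
Then $(z,\xi)\mapsto(z,U_n(z,\xi))$ is a Lipschitz isomorphism of $Z_0\oplus_\infty Y_n$ onto itself, with constants independent of $n$. If $\xi'=U_n(z,\xi)$, then
\begin{equation}\label{size}
\|\xi'\|\le C(\|\xi\|+\rho_n(z)),\qquad\|\xi\|\le C(\|\xi'\|+\rho_n(z)).
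\end{equation}
\end{Lem}

\begin{proof}
Since $\|\xi\|\le\rho/\kappa$, Lemma 4.2 and (\ref{Om}) show that $U_n$ is $K/\kappa$-Lipschitz, and they give the first inequality in (\ref{size}).

For $\lambda\ge0$ and $\rho=\rho_n(z)+\lambda$, put
$$\Psi(z,\xi',\lambda)=\Omega_{z,\rho}^{-1}(\xi'-c_{z,\rho}).$$
The solutions of $U_n(z,\xi)=\xi'$ are exactly the vectors $\xi=\Psi(z,\xi',\lambda)$ for which
\begin{equation}\label{fix}
\lambda=\kappa\|\Psi(z,\xi',\lambda)\|.
\end{equation}
We have $\|\Psi\|\le C(\|\xi'\|+\rho_n(z)+\lambda)$. If $C\kappa\le1/2$, the intermediate value theorem provides a solution of (\ref{fix}), and every solution satisfies the second inequality in (\ref{size}).

At a solution $\kappa\|\Psi\|<\rho$, and this persists in a neighbourhood. For two sets of data, indexed by 1 and 2, we have
$$\Psi_1-\Psi_2=\Omega_1^{-1}\big(\xi'_1-\xi'_2-(c_1-c_2)-(\Omega_1-\Omega_2)\Psi_2\big).$$
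By (\ref{Om}) and Lemma 4.2 it follows that, near a solution, $\Psi$ is $K/\kappa$-Lipschitz in all its variables, and $\kappa\|\Psi\|$ is $(C\eps+K\kappa)$-Lipschitz in $\lambda$. We fix $\eps$ so that $C\eps\le1/4$, and then $\kappa$ so that also $K\kappa\le1/4$.

The continuous function $\lambda\mapsto\lambda-\kappa\|\Psi\|$ is now strictly increasing near each of its zeros. So it has only one zero, and $U_n(z,\cdot)$ is bijective. By the contraction principle, applied near this zero, the solution $\lambda$ is a locally $K$-Lipschitz function of $(z,\xi')$. Hence $\xi$ is locally $K/\kappa$-Lipschitz in $(z,\xi')$, and therefore globally so.
\end{proof}

\begin{proof}[Proof of Theorem 2.1]
Part (ii) is Proposition 3.3. For (i), fix $A\subset\N$ and define $U$ on $Z_0\oplus_\infty(\sum_nY_n)_{c_0}$ by
$$U(z,(\xi_n))=(z,(\xi'_n)),\qquad\xi'_n=\begin{cases}U_n(z,\xi_n)&\text{if }n\in A,\\ \xi_n&\text{if }n\notin A.\end{cases}$$
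Since $\rho_n(z)\to0$, (\ref{size}) shows that $\|\xi_n\|\to0$ if and only if $\|\xi_n'\|\to0$. By Lemma 4.3, $U$ is a Lipschitz isomorphism of this space onto itself.

Let $n\in A$, $\xi_n=(x,u)$ and $\xi_n'=(x',u')$. The second component of $c_{z,\rho}$ minus the first one is $-f\otimes z$. Therefore
$$u'(\theta)-x'(\theta)-\theta\otimes z=(\Omega_{z,\rho}(\theta)\otimes I)\big(u(\theta)-x(\theta)-e\otimes z\big).$$
As $\Omega_{z,\rho}(\theta)$ is invertible, $U$ maps $X_\emptyset$ onto $X_A$.
\end{proof}

\section{COMPLEX STRUCTURES. ADDITIONAL REMARKS}

For Theorem 2.2 we replace the hairy ball theorem by the theorem of Borel and Serre [B-S]: if $n>3$, the tangent bundle of $S^{2n}$ has no continuous endomorphism with square $-I$.

\begin{proof}[Proof of Theorem 2.2]
Let $X'$ be the space $X(v)$ for $G_n=\R$ and $v_n=1$. Let $X''$ be the kernel of $\pi_0$ in the space $X(v)$ for $G_n=\ell_q^n$ and $v_n=0$. The decomposition $F_n=(\ell_q^n\oplus_q\ell_q^n)\oplus_\infty\R$ shows that $X_\emptyset$ is linearly isomorphic to $X''\oplus X''\oplus X'$. Put
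$$X=X_\N\oplus X',\qquad E=X'\oplus X''.$$
Both spaces embed into $c_0$, and by Theorem 2.1 (i) the space $X$ is Lipschitz isomorphic to $E\oplus E$.

Suppose that $J^2=-I$ on $X$. We apply Proposition 3.2 and (\ref{interp}) to the four entries of $J$. We obtain an operator $J_0$ on $\R^2$ and uniformly bounded operators $\widetilde J_n(\theta)$ on $F_n\oplus_\infty\R$, depending continuously on $\theta\in\Sigma_n$. If $D_\theta(\alpha,\beta)=(\alpha\theta,\beta)$, then
$$\widetilde J_n(\theta)^2+I\to0\qquad\text{and}\qquad\widetilde J_n(\theta)D_\theta-D_\theta J_0\to0$$
in norm as $n\to\infty$, uniformly in $\theta$.

By a partition of unity, choose $\theta^*\in F_n^*$ depending continuously on $\theta$, with $\theta^*(\theta)=1$ and $\|\theta^*\|\le2$. Then $D'_\theta(g,\beta)=(\theta^*(g),\beta)$ is a left inverse of $D_\theta$. Put
$$M_\theta=\widetilde J_n(\theta)-\big(\widetilde J_n(\theta)D_\theta-D_\theta J_0\big)D'_\theta.$$
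We have $M_\theta D_\theta=D_\theta J_0$. For large $n$ we also have $\|M_\theta^2+I\|<1$, so $M_\theta$ has no real eigenvalue. Thus $M_\theta$ induces an operator without real eigenvalues on
$$(F_n\oplus\R)/D_\theta(\R^2)=F_n/\R\theta.$$
These quotients form the tangent bundle of $S^{2n}$. Apply the holomorphic functional calculus to the function equal to $i$ on the upper half plane and to $-i$ on the lower one. The result is a continuous real endomorphism of this bundle with square $-I$, contrary to [B-S].
\end{proof}

\begin{Rem}
1) If $A\triangle B$ is finite, then $X_A$ and $X_B$ consist of the same sequences $(z,(u_n))$ and have equivalent norms. So $X_A$ and $X_B$ are linearly isomorphic exactly when $A\triangle B$ is finite. In particular the Lipschitz class of $X_\emptyset$ contains a continuum of linear classes, which is the largest possible number for a separable space.

\medskip
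2) The duals do not distinguish our spaces. By (\ref{tail}) and the density of its range, $\pi_0$ is a quotient map onto $Z_0$. The formula $\varphi\mapsto\lim_k\varphi\circ\Pi_k$ defines a bounded linear extension operator from $(\ker\pi_0)^*$ to $X_A^*$. Hence $X_A^*$ is isomorphic to $Z_0^*\oplus(\ker\pi_0)^*$, and this space does not depend on $A$.

\medskip
3) The character $T\mapsto T_0$ vanishes on the finite rank operators of $X_A$ and is continuous for bounded pointwise convergence. So the spaces $X_A$ fail the bounded approximation property. This is inherent in our method, since the continuity of the trace is what gives Proposition 3.2 (iii).
\end{Rem}

\bigskip
\centerline{REFERENCES}
\bigskip\noindent
[A-L] I. AHARONI, J. LINDENSTRAUSS, Uniform equivalence between Banach spaces, {\sl Bull. Amer. Math. Soc.}, 84 (1978), 281-283.

\medskip\noindent
[B-L] F. BAUDIER, G. LANCIEN, Asymptotic and nonlinear geometries of Banach spaces and their interactions, arXiv:2512.00817.

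\medskip\noindent
[B-S] A. BOREL, J.-P. SERRE, Groupes de Lie et puissances r\'eduites de Steenrod, {\sl Amer. J. Math.}, 75 (1953), 409-448.

\medskip\noindent
[D] A.M. DAVIE, The approximation problem for Banach spaces, {\sl Bull. London Math. Soc.}, 5 (1973), 261-266.

\medskip\noindent
[E] P. ENFLO, A counterexample to the approximation problem in Banach spaces, {\sl Acta Math.}, 130 (1973), 309-317.

\medskip\noindent
[Gl] E.D. GLUSKIN, Diameter of the Minkowski compactum is approximately equal to $n$, {\sl Funct. Anal. Appl.}, 15 (1981), 57-58.

\medskip\noindent
[G-K-L] G. GODEFROY, N.J. KALTON, G. LANCIEN, Subspaces of $c_0(\N)$ and Lipschitz isomorphisms, {\sl Geom. Funct. Anal.}, 10 (2000), 798-820.

\medskip\noindent
[H-M] U. HAAGERUP, M. MUSAT, On the best constants in noncommutative Khintchine-type inequalities, {\sl J. Funct. Anal.}, 250 (2007), 588-624.

\medskip\noindent
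[M] P. MANKIEWICZ, A superreflexive Banach space $X$ with $L(X)$ admitting a homomorphism onto the Banach algebra $C(\beta\N)$, {\sl Israel J. Math.}, 65 (1989), 1-16.

\medskip\noindent
[O1] OPENAI, Lipschitz equivalent separable Banach spaces need not be linearly isomorphic, {\sl preprint}, September 2026, github.com/openai/math.

\medskip\noindent
[O2] OPENAI, Bi-Lipschitz absorption of $c_0$ without a linear copy of $c_0$, {\sl preprint}, September 2026, github.com/openai/math.

\medskip\noindent
[R] M. RIBE, Existence of separable uniformly homeomorphic nonisomorphic Banach spaces, {\sl Israel J. Math.}, 48 (1984), 139-147.

\medskip\noindent
[S] S.J. SZAREK, A superreflexive Banach space which does not admit complex structure, {\sl Proc. Amer. Math. Soc.}, 97 (1986), 437-444.

\medskip\noindent
[T] R. TANAKA, Nonisomorphic separable Banach spaces at Lipschitz distance one, arXiv:2611.06493.

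\end{document}
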